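\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cU{\mathcal U}
\def\ltwo{\mathrm L^2}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Anderson localisation along horocycles for surfaces of constant negative
curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study one-dimensional Schr\"odinger operators whose potentials are obtained by
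sampling a function along the horocycle flow of a compact surface of constant negative
curvature. Take any non-constant real-analytic function and any coupling constant
outside a discrete set, for instance any small non-zero coupling. We prove that, above
an explicit threshold which tends to zero with the coupling, the Lyapunov exponent has
only isolated zeros and the spectrum is almost surely pure point with exponentially
decaying eigenfunctions. For vibrating strings with a non-constant real-analytic density
satisfying Kushnirenko's condition, localisation holds on the whole spectrum. Thus a
uniquely ergodic analytic flow of zero entropy localises waves at arbitrarily weak
coupling, as a random medium does.
\end{abstract}

\section{Introduction}

Horocycle flows are minimal, uniquely ergodic and of zero entropy, and yet they have many
features of random systems. Spectral theory offers two ways of measuring how far this
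goes. The first is to study the generator of the flow. The second, which depends on much
more than correlations, is to use an orbit as a medium and to ask whether waves propagate
through it or get trapped.

The first question has a long history. In 1953, O. S. Parasyuk \cite{Par53} proved that
the classical horocycle flows have countable Lebesgue spectrum. In 1974, A. G.
Kushnirenko \cite{Kus74} obtained mixing for the time changes satisfying a positivity
condition, which B. Marcus \cite{Mar77} removed in 1977. Absolute continuity of the
spectrum of time changes was established by G. Forni and C. Ulcigrai \cite{FU12} and by
R. Tiedra de Aldecoa \cite{Tie12,Tie15}, and countable Lebesgue spectrum by B. Fayad,
G. Forni and A. Kanigowski \cite{FFK21}. So the generator does not distinguish these flows
from Bernoulli flows.

For the second question, the delicate regime is that of weak coupling or high energy. In
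that regime, analytic Diophantine quasi-periodic potentials give absolutely continuous
spectrum \cite{DS75,Eli92}, whereas random potentials \cite{GMP77} and potentials
generated by hyperbolic maps \cite{CS95,BS00,ADZ24} give positive Lyapunov exponents and
localisation. Parabolic systems are expected to behave as the random ones. The usual test
case is the skew-shift, for which localisation is known at large coupling \cite{BGS01} and
conjectured at every coupling \cite[Ch.~15]{Bou05}. Apart from partial results for special
frequencies \cite{Bou02}, the weak coupling localisation theorems that we know of in zero
entropy concern discontinuous or unbounded sampling functions \cite{JK19,SW26}, or unitary
models \cite{Bou05,Kru13,CW21}.

We prove here that the expected behaviour does occur for the horocycle flow
$\{\phi_s\}_{s\in\R}$ on the unit tangent bundle $M$ of a compact surface of constant
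negative curvature. Let $X_f$ be the geodesic vector field and let $W$ be any non-constant
real-analytic function on $M$. Then, for all $\lambda\in\R$ outside a discrete set and for
almost every $x\in M$, the operator
$$
-\frac{\d^2}{\d s^2}+\lambda W\big(\phi_s(x)\big)
$$
has dense pure point spectrum, with exponentially decaying eigenfunctions, in the
half-line $E>\max\lambda(W+\frac12X_fW)$. This covers all small $\lambda\ne0$, and then the
whole spectrum except an interval of length $O(|\lambda|)$ at its bottom. We also show that
the Lyapunov exponent is given to leading order in $\lambda$ by the spectral density of $W$
for the horocycle flow, which ties the second question to the first. For the string
operators $-\rho(\phi_s(x))^{-1}\d^2/\d s^2$ nothing has to be left out: if $\rho>0$ is
real-analytic, non-constant and $2\rho+X_f\rho>0$, then the whole spectrum is almost surely
pure point. To our knowledge, this is the first smooth flow of zero entropy for which every
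non-constant analytic function is shown to produce localisation at weak coupling.

We start, as \cite{Tie15} does, from a positive commutator with the geodesic flow. It gives
a scaling identity for the Floquet exponent of R. Johnson and J. Moser \cite{JM82}. By
continuing this identity to complex geodesic times, we find that the Lyapunov exponent is
analytic. This step adapts the theory of monotonic cocycles of A. Avila and R. Krikorian
\cite{AK15}, including their use of asymptotically holomorphic extensions, and it is akin
to complex scaling \cite{AC71} and to Mourre's method \cite{Mou81}. Localisation requires
two more steps. First, we use the equidistribution of horocycles to show that, for
\emph{every} $x$, the Green function of an interval decays unless the energy is very close
to a Dirichlet eigenvalue (statements of this type for quasi-periodic potentials appear in
\cite{GS08,JK19}). Second, we observe that the \emph{opposite} horocycle flow acts as an
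electric field: it raises the eigenvalues on the left of the origin and lowers those on the
right. This rules out double resonances. It replaces the independence used for random
potentials \cite{DK89}, and the removal of frequencies used for shifts and skew-shifts
\cite{BG00,BGS01}.

The paper is organised as follows. In Section \ref{Sec_Lyap}, we introduce the operators
and our hypothesis (Assumption \ref{ass}), we prove the regularity of the Lyapunov exponent
(Proposition \ref{Prop_reg}), we compute it at weak coupling (Proposition
\ref{Prop_weak}), and we prove its positivity (Theorem \ref{Thm_pos}). In Section
\ref{Sec_pp}, we bound the density of states (Lemma \ref{Lem_ids}), we carry out the two
steps above (Propositions \ref{Prop_green} and \ref{Prop_double}), and we obtain spectral
and dynamical localisation (Proposition \ref{Prop_loc} and Theorem \ref{Thm_main}). The
cases left open are listed in Remark \ref{Rem_final}.

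\section{Lyapunov exponent}\label{Sec_Lyap}

In this section, we show that the Lyapunov exponent is regular above an explicit energy,
and we use this to control its zeros. The letters $C,c$ denote positive constants which may
change from line to line. Functions are complex-valued unless otherwise stated.

Let $M=\Gamma\backslash\mathrm{PSL}(2,\R)$ be the unit tangent bundle of a compact connected
orientable surface of curvature $-1$, with Haar probability measure $\mu$ and with the
distance $d$ of a left-invariant metric. The geodesic flow $f_t$, the horocycle flow
$\phi_s$ and the opposite horocycle flow $\theta_r$ are the right multiplications by
$$
\begin{pmatrix}\e^{-t/2}&0\\0&\e^{t/2}\end{pmatrix},\qquad
\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\r&1\end{pmatrix}.
$$
They preserve $\mu$, and we write $X_f,X_\phi,X_\theta$ for their vector fields.
Multiplying matrices, one finds
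\begin{align}
f_t\circ\phi_s&=\phi_{\e^ts}\circ f_t,\label{eq_comm1}\\
\phi_{s/(1-rs)}\circ\theta_r&=\theta_{r(1-rs)}\circ f_{-2\ln(1-rs)}\circ\phi_s
\qquad(rs<1).\label{eq_comm2}
\end{align}
We use three properties of the horocycle flow.
\begin{enumerate}
\item[(i)] It is minimal and uniquely ergodic \cite{Hed36,Fur73}.
\item[(ii)] One has $d(\phi_s(x),\phi_s(y))\le C(1+s^2)\,d(x,y)$, because the adjoint action
of the corresponding matrix is a polynomial of degree $2$ in $s$.
\item[(iii)] There is $\beta\in(0,1)$ such that, for all Lipschitz functions $F$, all
$x\in M$ and all $T\ge1$,
$$
\bigg|\int_0^T\d s\,F\big(\phi_s(x)\big)-T\int_M\d\mu\,F\bigg|
\le C\,\|F\|_{\rm Lip}\,T^{1-\beta}.
$$
Here $\|\cdot\|_{\rm Lip}$ includes the supremum norm. With a $C^k$-norm on the right-hand
side, this is due to M. Burger \cite{Bur90} (see also \cite{FF03}). The Lipschitz version
follows, with a smaller $\beta$, by mollifying $F$ at a scale equal to a small negative
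power of $T$.
\end{enumerate}

Let $V,\rho\in C^\infty(M;\R)$ with $\rho>0$. For $x\in M$, the operator
$$
H_x:=\frac1{\rho(\phi_s(x))}\Big(-\frac{\d^2}{\d s^2}+V\big(\phi_s(x)\big)\Big)
$$
is self-adjoint in $\ltwo\big(\R,\rho(\phi_s(x))\,\d s\big)$ on the Sobolev space of order
$2$. It is a Schr\"odinger operator if $\rho=1$, and a string operator if $V=0$. We set
$$
D:=2+X_f,
$$
and we assume the following in the whole paper.

\begin{Assumption}\label{ass}
The function $D\rho$ is strictly positive.
\end{Assumption}

This is Kushnirenko's condition \cite{Kus74} for the time change $\rho^{-1/2}X_\phi$. It
holds for all $\rho$ which are $C^1$-close to $1$. We define the threshold
$$
E_0:=\max_M\frac{DV}{D\rho},
$$
so that $E>E_0$ if and only if $D(V-E\rho)<0$ on $M$. Since
$[-X_\phi^2+q,X_f]=2(-X_\phi^2+q)-Dq$, this inequality is a positive commutator condition at
energy $E$. One has $E_0=\max(V+\frac12X_fV)$ if $\rho=1$, and $E_0=0$ if $V=0$.

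The equation $H_xu=zu$ is the case $q=V-z\rho$ of
\begin{equation}\label{eq_ode}
u''(s)=q\big(\phi_s(x)\big)\,u(s),\qquad q\in C(M).
\end{equation}
Let $A_T(x)$ be the matrix mapping $(u(0),u'(0))$ to $(u(T),u'(T))$. The Lyapunov exponent
is
$$
L(q):=\lim_{T\to\infty}\frac1T\int_M\d\mu\,\ln\|A_T\|\ge0,
$$
and we abbreviate $\gamma(z):=L(V-z\rho)$. We need two standard facts.
\begin{enumerate}
\item[(iv)] One has $L(\overline q)=L(q)$, and $z\mapsto L(q_0+zq_1)$ is subharmonic on
$\C$ for all $q_0,q_1\in C(M)$ (it is the decreasing limit, along $T=2^n$, of continuous
subharmonic functions \cite{CS83}).
\item[(v)] If $u$ solves \eqref{eq_ode} and $J$ is an interval of length $1$, then
$\sup_J(|u|^2+|u'|^2)\le C\int_J|u|^2$, with $C$ depending only on a bound for
$\|q\|_\infty$.
\end{enumerate}

We first consider $q$ in the open convex set $\cP:=\{q\in C(M)\mid\im q<0\}$.

\begin{Lemma}\label{Lem_weyl}
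Let $\varepsilon\in(0,1]$, $\|q\|_\infty\le K$ and $\im q\le-\varepsilon$. The constants
below depend only on $K$ and $M$.
\begin{enumerate}
\item[(a)] For each $x\in M$, equation \eqref{eq_ode} has a unique solution $u_x$ which is
square integrable on $(0,\infty)$ and satisfies $u_x(0)=1$. The function
$m_q(x):=u_x'(0)$ satisfies $c\,\varepsilon\le\im m_q\le|m_q|\le C\varepsilon^{-1}$, and
$$
u_x(s)=\exp\int_0^s\d r\,m_q\big(\phi_r(x)\big),\qquad s\in\R.
$$
\item[(b)] The map $q\mapsto m_q$ is holomorphic from $\cP$ to $C(M)$. If
$\|q\|_{\rm Lip}\le K$, then $\|m_q\|_{\rm Lip}\le C\varepsilon^{-5}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The Dirichlet operator $Q=-\d^2/\d s^2+q(\phi_s(x))$ in $\ltwo(0,\infty)$ satisfies
$|\langle v,Qv\rangle|\ge\varepsilon\|v\|^2$, and so does its adjoint. Hence $Q$ is
invertible, which gives the existence and the uniqueness of $u=u_x$. An integration by parts
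shows that
$$
F(s):=\im\big(\overline{u(s)}u'(s)\big)
=\int_s^\infty\d r\,\big|\im q\big(\phi_r(x)\big)\big|\,|u(r)|^2>0.
$$
So $u$ has no zero, and uniqueness implies $u'(s)/u(s)=m_q(\phi_s(x))$. By (v),
$$
F(s)-F(s+1)\ge c\,\varepsilon\big(|u(s)|^2+|u'(s)|^2\big)\ge c\,\varepsilon F(s).
$$
For $s=0$, we get $\im m_q\ge c\,\varepsilon(1+|m_q|^2)$, and thus the bounds on $m_q$. By
iteration, we get $F(s)\le C\varepsilon^{-1}\e^{-c\varepsilon s}$, and thus
\begin{equation}\label{eq_decay}
|u_x(s)|^2\le C\varepsilon^{-2}\e^{-c\varepsilon s},\qquad s\ge0.
\end{equation}

(b) Let $u$ and $v$ be the solutions associated with $(q,x)$ and $(p,y)$. Integrating the
derivative of their Wronskian gives
$$
m_q(x)-m_p(y)=-\int_0^\infty\d s\,\big(q(\phi_s(x))-p(\phi_s(y))\big)\,u(s)\,v(s).
$$
With $p=q$, this formula and \eqref{eq_decay} give the continuity of $m_q$ and, by (ii), the
Lipschitz bound. With $y=x$, they show first that $q\mapsto m_q$ is locally Lipschitz, and
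then that it has the complex differential
$h\mapsto-\int_0^\infty\d s\,h(\phi_s(x))\,u_x(s)^2$.
\end{proof}

The Floquet exponent
$$
w(q):=-\int_M\d\mu\,m_q,\qquad q\in\cP,
$$
is therefore holomorphic. In the continuous frame $(1,m_q),(0,1)$, the matrix $A_T(x)$ is
triangular with diagonal entries $u_x(T)^{\pm1}$. Since $u_x$ decays, it follows that
$L(q)=\re w(q)$ on $\cP$. Under the hypotheses of Lemma \ref{Lem_weyl}, Cauchy's estimates
on the ball of radius $\varepsilon/2$ around $q$ give
\begin{equation}\label{eq_cauchy}
\|\d^jw_q\|\le C_j\,\varepsilon^{-j-1},\qquad j\ge0.
\end{equation}

The geodesic flow enters through the rescaled functions $q^t:=\e^{2t}q\circ f_t$. By
\eqref{eq_comm1}, if $u$ solves \eqref{eq_ode} for $(q,f_t(x))$, then $s\mapsto u(\e^ts)$
solves \eqref{eq_ode} for $(q^t,x)$. So $m_{q^t}=\e^tm_q\circ f_t$ and $w(q^t)=\e^tw(q)$.
Differentiating at $t=0$, we obtain the identity
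\begin{equation}\label{eq_virial}
\d w_q(Dq)=w(q),\qquad q\in\cP\cap C^1(M).
\end{equation}
It lets us extend $w$ to the set $\cO:=\{p\in C^\infty(M;\R)\mid Dp<0\}$.

\begin{Proposition}[Regularity]\label{Prop_reg}
Let $p\in\cO$.
\begin{enumerate}
\item[(a)] For each $k\ge1$, there is a ball $\cU$ of $C^{k+3}(M)$ centred at $p$ such that
$w$ and its differentials up to order $k$, taken in $C^{k+3}(M)$, are bounded on
$\cU\cap\cP$. In particular, $w$ and its differentials of order less than $k$ have Lipschitz
extensions to $\{q\in\cU\mid\im q\le0\}$.
\item[(b)] The extension satisfies $L(p)=\re w(p)$.
\item[(c)] If $\cF$ is a finite-dimensional space of real-valued real-analytic functions on
$M$, then $L$ is real-analytic on $\cF\cap\cO$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) Set $n:=k+2$ and $S_\varepsilon:=\sum_{j=0}^n(i\varepsilon D)^j/j!$. If $\cU$ and
$\varepsilon_0>0$ are small enough, then
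\begin{equation}\label{eq_sign}
\im S_\varepsilon q=\im q+\varepsilon D\re q+O(\varepsilon^2)\le\im q-c\,\varepsilon,
\qquad q\in\cU,~\varepsilon\in[0,\varepsilon_0].
\end{equation}
Take $q\in\cU\cap\cP$, so that $S_\varepsilon q\in\cP\cap C^1(M)$. We have
$\partial_\varepsilon S_\varepsilon=iDS_\varepsilon-i^{n+1}\varepsilon^nD^{n+1}/n!$. When we
differentiate $\e^{-i\varepsilon}w(S_\varepsilon q)$ in $\varepsilon$, the contribution of
$iDS_\varepsilon$ cancels that of $\e^{-i\varepsilon}$, by \eqref{eq_virial}. Hence
\begin{equation}\label{eq_formula}
w(q)=\e^{-i\varepsilon_0}w(S_{\varepsilon_0}q)+\frac{i^{n+1}}{n!}
\int_0^{\varepsilon_0}\d\varepsilon\,\e^{-i\varepsilon}\varepsilon^n\,
\d w_{S_\varepsilon q}\big(D^{n+1}q\big).
\end{equation}
By \eqref{eq_cauchy} and \eqref{eq_sign}, the $j$-th differential in $q$ of the integrand is
$O(\varepsilon^{n-j-2})$, uniformly on $\cU\cap\cP$. It is thus bounded for $j\le k$, and so
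are the differentials of the first term. The last claim follows because $\cU\cap\cP$ is
convex.

(b) By (a) and (iv), $L(p-z)$ tends to $\re w(p)$ as $z\to0$ in $\C\setminus\R$. A
subharmonic function is at each point the limit of its means over small discs. So
$L(p)=\re w(p)$.

(c) Let $p\in\cF\cap\cO$, and let $\cF_\C$ be the complex span of $\cF$ and $1$. The function
$(t,x)\mapsto q^t(x)$ is real-analytic for $q\in\cF_\C$, and $M$ is compact. So
$\|D^jq\|_{C^1}\le C^{j+1}j!\,\|q\|_\infty$ on $\cF_\C$, and for small $\varepsilon$ we can
take for $S_\varepsilon$ the full series $\e^{i\varepsilon D}$. Then \eqref{eq_sign} still
holds for $q\in\cF_\C$ near $p$, and \eqref{eq_formula} holds without the integral:
$w(q)=\e^{-i\varepsilon_0}w(S_{\varepsilon_0}q)$ for $q\in\cF_\C\cap\cP$ near $p$. As
$S_{\varepsilon_0}p\in\cP$, the right-hand side is holomorphic in a full neighbourhood of
$p$ in $\cF_\C$. We conclude by (b).
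\end{proof}

In particular, $L$ is continuous on $\cO$ for the $C^\infty$ topology, $\gamma$ is smooth on
$(E_0,\infty)$, and for each compact interval $I\subset(E_0,\infty)$ we have
\begin{equation}\label{eq_lip}
|\gamma(E+i\varepsilon)-\gamma(E)|\le C\varepsilon,\qquad E\in I,~\varepsilon\in[0,1].
\end{equation}

Next, we compute $L$ at weak coupling. For $W\in C^\infty(M;\R)$, let $\nu_W$ be the spectral
measure of $W$ for the horocycle flow, that is, the even measure such that
$\int_M\d\mu\,W\,(W\circ\phi_s)=\int_\R\d\nu_W(\xi)\,\e^{is\xi}$. The formula below is the
one familiar for random potentials \cite{PF92}.

\begin{Proposition}[Weak coupling]\label{Prop_weak}
The measure $\nu_W$ has a continuous density $S_W$ on $(0,\infty)$, which is not identically
zero unless $W$ is constant. Uniformly for $E$ in compact subsets of $(0,\infty)$, one has
$$
L(\lambda W-E)=\frac{\pi S_W(2\sqrt E)}{4E}\,\lambda^2+O(|\lambda|^3)
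\quad\hbox{as $\lambda\to0$}.
$$
\end{Proposition}

\begin{proof}
Let $z=k^2$ with $\re k>0$ and $\im k>0$. By Lemma \ref{Lem_weyl}, the function
$m=m_{\lambda W-z}$ has an expansion $m=ik+\lambda m_1+\lambda^2m_2+\cdots$ in $C(M)$, and it
solves the Riccati equation $X_\phi m+m^2=\lambda W-z$. Thus
$$
(X_\phi+2ik)m_1=W\qquad\hbox{and}\qquad(X_\phi+2ik)m_2=-m_1^2.
$$
Since $X_\phi$ is skew-adjoint in $\ltwo(M,\mu)$, and since $W$ is real and $\nu_W$ is even,
$$
\int_M\d\mu\,m_1^2=\int_\R\frac{\d\nu_W(\xi)}{(2ik+i\xi)(2ik-i\xi)}
=\frac1{2k}\int_\R\frac{\d\nu_W(\xi)}{\xi-2k}.
$$
Integrating the two equations over $M$, we obtain
$$
w(\lambda W-z)=-ik+\frac{i\lambda}{2k}\int_M\d\mu\,W
+\frac{\lambda^2}{4ik^2}\int_\R\frac{\d\nu_W(\xi)}{\xi-2k}+\cdots
$$
Now $-E\in\cO$ for $E>0$. So, by Proposition \ref{Prop_reg}(a), the left-hand side and its
first three derivatives in $\lambda$ extend continuously to $z=E$ for small real $\lambda$.
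In particular, the Borel transform of $\nu_W$ extends continuously to $(0,\infty)$.
Therefore $\nu_W$ has a continuous density $S_W$ there, and the imaginary part of the
boundary value is $\pi S_W$. Taylor's formula and Proposition \ref{Prop_reg}(b) give the
asymptotics. Finally, ergodicity implies that $2\int_0^\infty S_W$ is the variance of $W$.
\end{proof}

\begin{Theorem}[Positivity]\label{Thm_pos}
Let $Z:=\{E>E_0\mid\gamma(E)=0\}$.
\begin{enumerate}
\item[(a)] Let $W$ be real-valued, real-analytic and non-constant. There is a set
$\cE_W\subset\R$ without accumulation point in $\R$ such that, if $\rho=1$, $V=\lambda W$ and
$\lambda\notin\cE_W$, then $Z$ is discrete in $(E_0,\infty)$.
\item[(b)] If $\rho=1$, then $Z$ has Lebesgue measure zero for all $V$ in a dense $G_\delta$
subset of $C^\infty(M;\R)$.
\item[(c)] If $V=0$ and $\rho$ is real-analytic and non-constant, then $Z$ is discrete in
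$(0,\infty)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(a) The function $G(\lambda,E):=L(\lambda W-E)$ is real-analytic on the open convex set
$\Omega:=\{(\lambda,E)\mid\lambda DW<2E\}$ by Proposition \ref{Prop_reg}(c), and it is not
identically zero by Proposition \ref{Prop_weak}. Let $\cE_W$ be the set of $\lambda$ for
which $G(\lambda,\cdot)$ vanishes on the whole half-line $\{E\mid(\lambda,E)\in\Omega\}$. For
the other values of $\lambda$, the zeros are isolated. Suppose that a bounded open interval
$J$ contains infinitely many points of $\cE_W$ and one of their accumulation points. For
all large $E$ we have $J\times\{E\}\subset\Omega$, and $G(\cdot,E)$ then vanishes on $J$. So
$G$ vanishes on an open subset of $\Omega$, a contradiction.

(b) The function $(V,a)\mapsto L(V-E_0-a)$, with $E_0=E_0(V)$, is continuous on
$C^\infty(M;\R)\times(0,\infty)$. So, for each integer $j\ge1$, the Lebesgue measure of
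$\{a\in[1/j,j]\mid L(V-E_0-a)=0\}$ is an upper semicontinuous function of $V$. The common
zero set of these functions is a $G_\delta$. It is dense by (a), since real-analytic
functions are dense in $C^\infty(M;\R)$.

(c) By Proposition \ref{Prop_reg}(c), it is enough to show that $\gamma$ is not identically
zero on $(0,\infty)$. We begin with a comparison principle. Let $q,g\in C^1(M)$ be strictly
positive, and let $u$ solve \eqref{eq_ode} with $u(0)=1$ and $u'(0)=g(x)$. Then $n:=u'/u$ is
positive and bounded on $[0,\infty)$, and $n'+n^2=q(\phi_s(x))$. As the entries of $A_T(x)$
are non-negative, we have $\ln\|A_T(x)\|=\int_0^Tn+O(1)$. Comparing $n(s)$ with
$g(\phi_s(x))$, we get
$$
X_\phi g+g^2\ge q~\Longrightarrow~L(q)\le\int_M\d\mu\,g,\qquad
X_\phi g+g^2\le q~\Longrightarrow~L(q)\ge\int_M\d\mu\,g.
$$

Suppose now that $\gamma=0$ on $(0,\infty)$. The function $\ell(k):=\gamma(k^2)$ is
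subharmonic on $\C$. It satisfies $0\le\ell(k)\le C|k|$, as one sees by writing the equation
for $(u,u'/|k|)$, and it vanishes on $\R$. Set $a:=\int_M\d\mu\,\rho^{1/2}$. The first
implication, with $q=y^2\rho$ and $g=y\rho^{1/2}+C$ for a large $C$ independent of $y>0$,
gives $\ell(iy)\le ay+C$. The Phragm\'en--Lindel\"of principle, applied in the two upper
quadrants, shows that $\ell(k)-a\im k$ is bounded from above in the upper half-plane. As
this function vanishes on $\R$, we infer that
\begin{equation}\label{eq_PL}
\ell(iy)\le ay,\qquad y>0.
\end{equation}
On the other hand, take $b>0$ with $b^2<\int_M\d\mu\,\rho$. By unique ergodicity, there is
$T$ such that $\rho_T:=\frac1T\int_0^T\d s\,\rho\circ\phi_s>b^2$ on $M$. The function
$h:=-\int_0^T\d s\,(1-s/T)\,\rho\circ\phi_s$ satisfies $X_\phi h=\rho-\rho_T$. So, for small
$y>0$, the function $g:=by+y^2h$ is positive and
$$
X_\phi g+g^2=y^2\big(\rho-\rho_T+(b+yh)^2\big)\le y^2\rho.
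$$
The second implication gives $\ell(iy)\ge by+O(y^2)$, and \eqref{eq_PL} yields $b\le a$.
Hence $\int_M\d\mu\,\rho\le(\int_M\d\mu\,\rho^{1/2})^2$, which forces $\rho$ to be constant.
\end{proof}

\section{Pure point spectrum}\label{Sec_pp}

A positive Lyapunov exponent excludes absolutely continuous spectrum, but it does not exclude
singular continuous spectrum. In this section, we prove that above $E_0$ it implies
localisation, for arbitrary smooth $V$ and $\rho$ satisfying Assumption \ref{ass}. We first
collect some facts on ergodic operators.

\subsection{Density of states and generalised eigenfunctions}

Let $P_x(\cdot)$ be the spectral measure of $H_x$. The following results are standard; see
\cite{JM82,PF92} for (vi) and (vii), and \cite[Sec.~C]{Sim82} for (viii).
\begin{enumerate}
\item[(vi)] For $q\in C(M;\R)$ and almost every $x$, the number of zeros per unit length of
any non-zero real solution of \eqref{eq_ode} converges to a constant $n(q)$. By Sturm's
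comparison theorem, $n(q)$ is non-increasing in $q$.
\item[(vii)] The function $N(E):=n(V-E\rho)$ is the integrated density of states. The
support of the measure $\d N$ is equal to $\sigma(H_x)$ for every $x$. If a Borel set has
$\d N$-measure zero, then its spectral projection $P_x$ vanishes for almost every $x$.
\item[(viii)] For every $x$, the measure $P_x$ is carried by the set of $E$ for which
$H_xu=Eu$ has a non-zero polynomially bounded solution.
\end{enumerate}
These results are usually stated for $\rho=1$. The general case reduces to that one by
Liouville's substitution, with new variable $\int_0^s\d r\,\rho(\phi_r(x))^{1/2}$ and new
unknown $\rho^{1/4}u$. It transforms $H_x$ into a Schr\"odinger operator with a smooth
potential sampled along the flow of $\rho^{-1/2}X_\phi$, which is again minimal and uniquely
ergodic.

\begin{Lemma}\label{Lem_ids}
The function $N$ is strictly increasing and locally Lipschitz on $(E_0,\infty)$. In
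particular, $[E_0,\infty)\subset\sigma(H_x)$ for every $x$, and for each Borel set
$Z\subset(E_0,\infty)$ of Lebesgue measure zero one has $P_x(Z)=0$ for almost every $x$.
\end{Lemma}

\begin{proof}
Let $E>E_0$ and $q:=V-E\rho$. At a point where $q$ is maximal, we have $2q=Dq<0$. So $q<0$
on $M$, and $N(E)>0$. Since $q^t=q+tDq+O(t^2)$, we have $q-Ct\rho\le q^t\le q-ct\rho$ for
small $t>0$, locally uniformly in $E$. The rescaling of solutions gives $n(q^t)=\e^tn(q)$.
Therefore $N(E+ct)\le\e^tN(E)\le N(E+Ct)$. This proves the first claim, and the others follow
from (vii).
\end{proof}

The absence of gaps is not new. It also follows from A. Connes' theorem that the
$C^*$-algebra of the horocycle foliation has no non-zero projection \cite{Con94}.

\subsection{Pure point spectrum}

From now on, $I\subset(E_0,\infty)$ is a compact interval, and the constants may depend on
$I$, $V$ and $\rho$, but not on $x$. For a compact interval $\Lambda=[a,b]$, we write
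$\sigma(x,\Lambda)$ for the spectrum of the restriction of $H_x$ to $\Lambda$ with Dirichlet
boundary conditions. We set $\alpha:=\beta/6$, with $\beta$ as in (iii). The first estimate
holds without any exceptional set of $x$.

\begin{Proposition}[Decay away from resonances]\label{Prop_green}
Let $x\in M$, $E\in I$, $\delta\in(0,1/2]$, and let $\Lambda=[a,b]$ be an interval of length
$T$ such that $\dist(E,\sigma(x,\Lambda))\ge\delta$. Then every solution of $H_xu=Eu$
satisfies, for $a+1\le s\le b-1$,
$$
|u(s)|\le\exp\big(CT^{1-\alpha}\ln(1/\delta)\big)
\Big(\e^{-\gamma(E)(s-a)}|u(a)|+\e^{-\gamma(E)(b-s)}|u(b)|\Big).
$$
\end{Proposition}

\begin{proof}
For any interval $\Lambda=[a,b]$ of length $T\ge1$ and any $z\in\C$, let $v$ be the solution
of $H_xv=zv$ with $v(a)=0$ and $v'(a)=1$, and set $\Delta_\Lambda(z):=v(b)$.

We first estimate $\Delta_\Lambda$ at $z=E+i\varepsilon$ with $\varepsilon\in(0,1]$. Let
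$q:=V-z\rho$, and let $u_x$ and $m_q$ be as in Lemma \ref{Lem_weyl}. By (v),
$$
\im\big(\overline{v(b)}v'(b)\big)=\int_a^b\d s\,\im q\big(\phi_s(x)\big)\,|v(s)|^2
\le-c\,\varepsilon\big(|v(b)|^2+|v'(b)|^2\big).
$$
So $\zeta:=v'(b)/v(b)$ satisfies $\im\zeta<0$ and $|\zeta|\le C/\varepsilon$, and thus
$c\,\varepsilon\le|\zeta-m_q(\phi_b(x))|\le C/\varepsilon$. As the Wronskian of $v$ and $u_x$
is constant,
$$
\Delta_\Lambda(z)\,\big(\zeta-m_q(\phi_b(x))\big)=\frac{u_x(a)}{u_x(b)}
=\exp\bigg(-\int_a^b\d s\,m_q\big(\phi_s(x)\big)\bigg).
$$
We apply (iii) to $m_q$, and we use Lemma \ref{Lem_weyl}(b), the equality
$\re w(q)=\gamma(z)$ and \eqref{eq_lip}. This gives
$$
\ln|\Delta_\Lambda(E+i\varepsilon)|
=T\gamma(E)+O\big(\varepsilon T+\varepsilon^{-5}T^{1-\beta}\big).
$$
From now on $\varepsilon:=\frac12T^{-\alpha}$, so that
\begin{equation}\label{eq_det}
\ln|\Delta_\Lambda(E+ij\varepsilon)|=T\gamma(E)+O(T^{1-\alpha}),\qquad j=1,2.
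\end{equation}

We now go down to the real axis. The function $\Delta_\Lambda$ is entire of order at most
$1/2$, and its zeros are the points of $\sigma(x,\Lambda)\subset\R$. Let $d_1,d_2,\ldots$ be
the distances from $E$ to these zeros. Hadamard's theorem gives
\begin{equation}\label{eq_had}
\frac{|\Delta_\Lambda(E+i\eta)|^2}{|\Delta_\Lambda(E+i\varepsilon)|^2}
=\prod_l\frac{d_l^2+\eta^2}{d_l^2+\varepsilon^2},\qquad\eta\ge0.
\end{equation}
Taking $\eta=0$, we obtain for every interval of length $T\ge1$
\begin{equation}\label{eq_upper}
\ln|\Delta_\Lambda(E)|\le T\gamma(E)+CT^{1-\alpha}.
\end{equation}
For a lower bound, we use the inequality
$$
\ln\frac{d^2+\varepsilon^2}{d^2}
\le3\ln(1/\delta)\,\ln\frac{d^2+4\varepsilon^2}{d^2+\varepsilon^2},\qquad d\ge\delta.
$$
It holds for $d\ge\varepsilon$ even without the factor $3\ln(1/\delta)$. For
$\delta\le d<\varepsilon$, its left-hand side is at most $2\ln(1/\delta)$ and the last
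logarithm is at least $\ln(5/2)>2/3$. If all $d_l\ge\delta$, then we sum this inequality over
$l$ and use \eqref{eq_had} with $\eta=0$ and $\eta=2\varepsilon$. We get
$$
\ln\frac{|\Delta_\Lambda(E+i\varepsilon)|}{|\Delta_\Lambda(E)|}
\le3\ln(1/\delta)\,
\ln\frac{|\Delta_\Lambda(E+2i\varepsilon)|}{|\Delta_\Lambda(E+i\varepsilon)|},
$$
and \eqref{eq_det} implies
\begin{equation}\label{eq_lower}
\ln|\Delta_\Lambda(E)|\ge T\gamma(E)-CT^{1-\alpha}\ln(1/\delta).
\end{equation}

Finally, every solution of $H_xu=Eu$ satisfies
$$
\Delta_{[a,b]}(E)\,u(s)=\Delta_{[s,b]}(E)\,u(a)+\Delta_{[a,s]}(E)\,u(b),
$$
since both sides are solutions with the same values at $a$ and $b$, and
$E\notin\sigma(x,\Lambda)$. The claim follows from \eqref{eq_upper} on the right-hand side
and \eqref{eq_lower} on the left-hand side.
\end{proof}

We say that two intervals $\Lambda_-,\Lambda_+$ are \emph{$\delta$-resonant at $x$} if some
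$E\in I$ is at distance at most $\delta$ from both $\sigma(x,\Lambda_-)$ and
$\sigma(x,\Lambda_+)$. We call \emph{adjustment} of an interval any interval obtained by
moving each of its endpoints by at most $1$.

\begin{Proposition}[Double resonances]\label{Prop_double}
There exist $R,\delta_0,C>0$ with the following property. Let $\delta\in(0,\delta_0]$, and
let $\Lambda_-,\Lambda_+\subset[-K,K]$ be intervals of length at least $3$ and at distance at
least $R$ from each other. Let $B$ be the set of $x\in M$ at which every pair of adjustments
of $\Lambda_-$ and $\Lambda_+$ is $\delta$-resonant. Then $B$ is closed and
$\mu(B)\le CK^4\delta$.
\end{Proposition}

\begin{proof}
The set $B$ is closed because Dirichlet eigenvalues are continuous in $x$. Choose $\delta_0$
such that the closed $\delta_0$-neighbourhood $I'$ of $I$ lies in $(E_0,\infty)$. The flow
$\phi_s$ translates the intervals and preserves $\mu$. So, after doubling $K$, we may assume
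that $\Lambda_-\subset[-K,-R/2]$ and $\Lambda_+\subset[R/2,K]$.

Let $g_r(s):=s/(1-rs)$ and $r_0:=1/(2K^2)$. For $r\in[0,r_0]$, the interval
$\Lambda_\pm^r:=g_r(\Lambda_\pm)$ is an adjustment of $\Lambda_\pm$. Fix $x\in M$, and let
$E_1^\pm(r)<E_2^\pm(r)<\cdots$ be the points of $\sigma(\theta_r(x),\Lambda_\pm^r)$. If $u$
solves \eqref{eq_ode} for $(q,\theta_r(x))$, then a direct calculation shows that
$\widetilde u(s):=(1-rs)\,u(g_r(s))$ solves $\widetilde u''=q_r\widetilde u$, with
$$
q_r(s):=(1-rs)^{-4}\,q\big(\phi_{g_r(s)}(\theta_r(x))\big).
$$
So the $E_j^\pm(r)$ are the eigenvalues of the Dirichlet problem
$-\widetilde u''+V_r\widetilde u=E\rho_r\widetilde u$ on the fixed interval $\Lambda_\pm$.
They are simple, hence smooth in $r$. By \eqref{eq_comm2},
$$
\partial_rq_r(s)\big|_{r=0}=\big(4sq+2sX_fq+X_\theta q\big)\big(\phi_s(x)\big)
=\big(2sDq+X_\theta q\big)\big(\phi_s(x)\big).
$$
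First-order perturbation theory gives the derivative of $E_j^\pm$ at $r=0$. Since $g_r$ and
$\theta_r$ are both flows, the same formula applies at each $r$:
\begin{equation}\label{eq_HF}
\frac{\d E_j^\pm}{\d r}(r)=\int_{\Lambda_\pm^r}\d s\,
\big(2sDq+X_\theta q\big)\big(\phi_s(\theta_r(x))\big)\,|u(s)|^2,
\end{equation}
where $q=V-E_j^\pm(r)\rho$ and $u$ is the normalised eigenfunction on $\Lambda_\pm^r$.

If $E_j^\pm(r)\in I'$, then $Dq\le-c$ and $|X_\theta q|\le C$ in \eqref{eq_HF}. Moreover,
$\pm s\ge R/2-1$ on $\Lambda_\pm^r$. Thus, if $R$ is large enough,
$$
\frac{\d E_j^+}{\d r}\le-1\quad\hbox{whenever $E_j^+\in I'$},\qquad
\frac{\d E_l^-}{\d r}\ge1\quad\hbox{whenever $E_l^-\in I'$}.
$$
In particular, an eigenvalue which leaves $I'$ cannot come back. So the set of
$r\in[0,r_0]$ for which both $E_j^+(r)$ and $E_l^-(r)$ are in $I'$ is an interval. On this
interval, $E_l^--E_j^+$ has derivative at least $2$, and hence $|E_l^--E_j^+|\le2\delta$ on a
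set of measure at most $2\delta$. By Sturm's theorems, only the indices $j,l\le CK$ can give
eigenvalues in $I'$. Therefore, the set of $r\in[0,r_0]$ for which $\Lambda_-^r$ and
$\Lambda_+^r$ are $\delta$-resonant at $\theta_r(x)$ has measure at most $CK^2\delta$. This
set contains every $r\in[0,r_0]$ such that $\theta_r(x)\in B$. As $\theta_r$ preserves $\mu$,
$$
\mu(B)=\frac1{r_0}\int_M\d\mu(x)\int_0^{r_0}\d r\,1_B\big(\theta_r(x)\big)\le CK^4\delta.
\qedhere
$$
\end{proof}

The two propositions combine in the usual way \cite{DK89}. We write $\chi_n$ for the
multiplication by the characteristic function of $[n,n+1]$.

\begin{Proposition}[Localisation]\label{Prop_loc}
Suppose that $\gamma>0$ on $I$.
\begin{enumerate}
\item[(a)] For almost every $x$, the spectrum of $H_x$ in $I$ is pure point, and each
eigenfunction $u$ with eigenvalue $E\in I$ satisfies
\begin{equation}\label{eq_expdecay}
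\limsup_{|s|\to\infty}|s|^{-1}\ln|u(s)|\le-\gamma(E).
\end{equation}
\item[(b)] For all $n\in\Z$, one has
$$
\int_M\d\mu(x)\,\sup_{t\in\R}\big\|\chi_n\,\e^{-itH_x}P_x(I)\,\chi_0\big\|
\le C\exp\big(-|n|^{\alpha/5}\big).
$$
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\gamma_0:=\min_I\gamma>0$, and let $n\in\Z$ with $|n|$ large. We apply Proposition
\ref{Prop_double} with $\delta_n:=\exp(-|n|^{\alpha/4})$ to the interval
$[-|n|^{1/2},|n|^{1/2}]$ and the interval with endpoints $2\sgn(n)|n|^{1/2}$ and $2n$. We
obtain a set $B_n$ with $\mu(B_n)\le Cn^4\delta_n$.

Let $x\notin B_n$ and $E\in I$, let $u$ solve $H_xu=Eu$, and set
$M_n(u):=\sup_{|s|\le3|n|}|u(s)|$. Proposition \ref{Prop_green} applies with
$\delta=\delta_n$ to an adjustment of at least one of the two intervals. The quantity
$T^{1-\alpha}\ln(1/\delta_n)$ is $O(|n|^{1/2-\alpha/4})$ for the first interval and
$O(|n|^{1-3\alpha/4})$ for the second. So at least one of the following holds:
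\begin{align}
\sup_{[0,1]}|u|&\le\exp\big(-\tfrac12\gamma_0|n|^{1/2}\big)\,M_n(u),\label{eq_alt1}\\
\sup_{[n,n+1]}|u|&\le\exp\big(-\gamma(E)|n|+C|n|^{1-3\alpha/4}\big)\,M_n(u).\label{eq_alt2}
\end{align}

(a) By the Borel--Cantelli lemma, almost every $x$ belongs to only finitely many $B_n$. Fix
such an $x$, and let $u$ be a non-zero polynomially bounded solution with $E\in I$. Since
$u$ does not vanish identically on $[0,1]$, the bound \eqref{eq_alt1} fails for all large
$|n|$. So \eqref{eq_alt2} holds for all large $|n|$, and this gives \eqref{eq_expdecay}. In
particular, $E$ is an eigenvalue. As there are at most countably many eigenvalues, (viii)
shows that the spectrum in $I$ is pure point. Eigenfunctions are bounded, so they all
satisfy \eqref{eq_expdecay}.

(b) It is enough to consider large $|n|$. Let $x\notin B_n$ be as in (a), and let $\{u_j\}$
be an orthonormal basis of the range of $P_x(I)$ made of eigenfunctions. On this range we
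have $\|v''\|\le C\|v\|$, and thus $|v(s)|\le C\|v\|$ for each $s$. Hence
$\sum_j|u_j(s)|^2\le C$, and (v) gives $\sum_jM_n(u_j)^2\le C|n|$. Each $u_j$ satisfies
\eqref{eq_alt1} or \eqref{eq_alt2}. Therefore
$$
\big\|\chi_n\,\e^{-itH_x}P_x(I)\,\chi_0\big\|\le\sum_j\|\chi_nu_j\|\,\|\chi_0u_j\|
\le C|n|\exp\big(-\tfrac12\gamma_0|n|^{1/2}\big).
$$
For $x\in B_n$, the norm is at most $1$. The claim follows by integration.
\end{proof}

We can now prove our main theorem.

\begin{Theorem}[Anderson localisation]\label{Thm_main}
Suppose that we are in one of the following cases.
\begin{enumerate}
\item[(a)] $\rho=1$ and $V=\lambda W$, where $W$ is any non-constant real-valued
real-analytic function and $\lambda$ is outside the discrete set $\cE_W$. This includes all
sufficiently small $\lambda\ne0$.
\item[(b)] $\rho=1$ and $V$ is in the dense $G_\delta$ subset of $C^\infty(M;\R)$ given by
Theorem \ref{Thm_pos}(b).
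\item[(c)] $V=0$, and $\rho>0$ is any non-constant real-analytic function such that
$2\rho+X_f\rho>0$.
\end{enumerate}
Then, for almost every $x\in M$, the spectrum of $H_x$ contains $[E_0,\infty)$ and is pure
point in $(E_0,\infty)$. Each eigenvalue $E>E_0$ satisfies $\gamma(E)>0$, and the
corresponding eigenfunction decays exponentially as in \eqref{eq_expdecay}. In case (c), one
has $\sigma(H_x)=[0,\infty)$, and $H_x$ has an orthonormal basis of exponentially decaying
eigenfunctions.
\end{Theorem}

\begin{proof}
Assumption \ref{ass} holds in the three cases. By Theorem \ref{Thm_pos}, the zero set $Z$ of
$\gamma$ in $(E_0,\infty)$ has Lebesgue measure zero. So Lemma \ref{Lem_ids} shows that
$[E_0,\infty)\subset\sigma(H_x)$ and that $P_x(Z)=0$ for almost every $x$. Since $\gamma$ is
continuous on $(E_0,\infty)$, the set $(E_0,\infty)\setminus Z$ is a countable union of
compact intervals on which $\gamma>0$, and Proposition \ref{Prop_loc}(a) applies to each of
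them. In case (c), we have $E_0=0$, and $H_x$ is non-negative and injective.
\end{proof}

We end with some comments on the scope of this theorem.

\begin{Remark}\label{Rem_final}
(a) By Proposition \ref{Prop_loc}(b), dynamical localisation holds on every compact interval
of $(E_0,\infty)$ which avoids the zeros of $\gamma$. In cases (a) and (c), these zeros are
isolated.

(b) Analyticity is not needed to obtain intervals of localisation. Let $W$ be any smooth
non-constant real function, and let $I\subset(0,\infty)$ be a compact interval on which
$S_W(2\sqrt E)>0$. Such intervals exist by Proposition \ref{Prop_weak}. For $\rho=1$,
$V=\lambda W$ and all small $\lambda\ne0$, Proposition \ref{Prop_loc} applies on $I$, and the
Lyapunov exponent is comparable to $\lambda^2$ there.

(c) The density in Theorem \ref{Thm_main}(c) can be arbitrarily close to a constant. By
Liouville's substitution, we thus also get Schr\"odinger operators whose spectrum is a
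half-line and is entirely pure point, and whose potentials are arbitrarily small analytic
functions sampled along analytic time changes of the horocycle flow.

(d) Several cases remain open. We prove nothing on the spectral type below $E_0$, where the
commutator need not have a sign. We do not know whether $\cE_W$ can contain a point other than
$0$. We do not treat surfaces of variable curvature, for which \eqref{eq_comm2} is not
available. Finally, the identity \eqref{eq_virial} uses dilations of the variable $s$, so our
proof does not apply to operators on $\Z$, and it does not settle the conjecture for the
skew-shift.
\end{Remark}

\end{document}
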